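# Hecke operators and the classification of tensor valuations on lattice polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the $\mathrm{SL}_n(\mathbb Z)$ equivariant, translation covariant tensor valuations on lattice polytopes, in every dimension $n\ge2$ and every rank. For $n\ge3$ this was known only up to rank eight. For $n\ge4$ the Ehrhart tensor coefficients form a basis. For $n=3$ there are further valuations, and all of them come from cusp forms for $\mathrm{SL}_2(\mathbb Z)$. The proof lets Hecke operators act on valuations.

## 1. Introduction

Let $n\ge 2$. We identify symmetric tensors of rank $r$ with the space $S_r\subset\mathbb C[e_1,\dots,e_n]$ of homogeneous polynomials of degree $r$, so that vectors are linear polynomials. Using complex rather than real coefficients changes no dimension below.

A map $Z$ from lattice polytopes in $\mathbb R^n$ to $S_r$ is a *valuation* if $Z(P)+Z(Q)=Z(P\cup Q)+Z(P\cap Q)$ whenever all four sets are lattice polytopes. It is *simple* if it vanishes in dimension less than $n$. Let $\mathrm{Val}_n^r$ be the space of valuations satisfying
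$$Z(gP)=gZ(P)\quad(g\in \mathrm{SL}_n(\mathbb Z)),\qquad Z(P+y)=\sum_{j=0}^r Z^{r-j}(P)\frac{y^j}{j!}\quad(y\in\mathbb Z^n)$$
for some $S_j$-valued functions $Z^j$.

The group $\mathrm{GL}_n(\mathbb Z)/\mathrm{SL}_n(\mathbb Z)$ splits this space as $\mathrm{Val}_n^{r,+}\oplus \mathrm{Val}_n^{r,-}$, and we write $Z=Z^++Z^-$. The first summand consists of the $\mathrm{GL}_n(\mathbb Z)$ equivariant valuations. In the second, $Z(gP)=\det(g)\,gZ(P)$.

The basic examples are the *Ehrhart tensors* $L_i^r\in \mathrm{Val}_n^{r,+}$, defined by
$$L^r(P)=\frac1{r!}\sum_{v\in P\cap\mathbb Z^n}v^r,\qquad L^r(kP)=\sum_{i=0}^{n+r}L^r_i(P)k^i .$$
Here $L_0^r=0$ for $r\ge1$.

### Previous results

* Betke and Kneser [BK] proved that $L^0_0,\dots,L^0_n$ is a basis of $\mathrm{Val}_n^0$.
* Ludwig and Silverstein [LS] proved that the Ehrhart tensors form a basis for $1\le r\le8$. In the plane this requires $\mathrm{GL}_2(\mathbb Z)$ equivariance; see [FLR, §1]. They found an additional planar valuation of rank nine, and wrote that they did not expect a similar classification for $r\ge9$.
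* Freyer, Ludwig and Rubey [FLR] determined $\mathrm{Val}_2^{r,+}$ for all $r$, and the corresponding planar valuations with values in power series. Böröczky, Domokos, Freyer, Haberl and Li [BDFHL] described the latter differently and observed that their dimensions match those of spaces of modular forms.

To my knowledge, the classification was open for every pair $n\ge3$, $r\ge9$.

### New results

Let $s_k$ be the dimension of the space of cusp forms of weight $k$ for $\mathrm{SL}_2(\mathbb Z)$, with $s_k=0$ for odd $k$. An *eigenform* means a normalized cuspidal Hecke eigenform for this group.

Attach the cusp $a/b$ to the direction $ae_1+be_2$, and put $\omega_\tau=\tau e_1+e_2$. Orient a lattice polygon $P$ counterclockwise. At a vertex $v$, let $v_-$ and $v_+$ be the cusps of the incoming and outgoing edges. For an eigenform $\varphi$ of weight $k$, for $i\ge1$, and for even $d\ge2$, define
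$$X^i_\varphi(P)=\sum_v\frac{v^i}{i!}\int_{v_-}^{v_+}\varphi(\tau)\,\omega_\tau^{k-2}\,d\tau,\qquad Y_\varphi(P)=\sum_v\int_{v_-}^{v_+}\varphi(\tau)\det(v,\omega_\tau)\,\omega_\tau^{k-3}\,d\tau,$$
$$E^{d,i}(P)=\sum_{\text{edges }v\to v'}\frac{v'^{\,i}-v^i}{i!}\,u^d .$$
Here $u$ is the primitive vector of the edge. All three are zero on points and segments. Their ranks are $k-2+i$, $k-3$ and $d+i$.

Let $\mathcal C_r$ be the set of all $X^i_\varphi$ and $Y_\varphi$ of rank $r$. Its size is
$$c(r)=s_{r+3}+\sum_{k\le r+1}s_k .$$
For a simple planar valuation $Z$, let $\mathrm{bd}\,Z$ be its sum over the oriented facets of a 3-polytope (see §7).

**Theorem 1.** *Let $r\ge1$.*

*(a) For $n\ge4$, the Ehrhart tensors $L_1^r,\dots,L_{n+r}^r$ form a basis of $\mathrm{Val}_n^r$.*

*(b) A basis of $\mathrm{Val}_3^r$ consists of $L_1^r,\dots,L^r_{r+3}$ and the valuations $\mathrm{bd}\,Z^+$, $\mathrm{bd}\,Z^-$ for $Z\in\mathcal C_r$. Thus $\dim \mathrm{Val}_3^r=r+3+2c(r)$.*

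*(c) A basis of $\mathrm{Val}_2^r$ consists of $L_1^r,\dots,L^r_{r+2}$, the valuations $Z^+,Z^-$ for $Z\in\mathcal C_r$, and the $E^{d,r-d}$ with $d$ even and $2\le d<r$.*

In dimension three, therefore, the Ehrhart tensors suffice exactly when $r\le8$ or $r=10$. In (c), the dimension of the plus part is due to [FLR]. The modular basis and the minus part are new.

**Corollary 2.** *Let $Z$ be an $\mathrm{SL}_n(\mathbb Z)$ equivariant valuation with values in $\mathbb C[[e_1,\dots,e_n]]$ and $Z(P+y)=e^yZ(P)$. If $n\ge4$, then $Z$ is a unique, possibly infinite, linear combination of the series $\sum_rL^r_{r-d}$, $d\ge-n$. If $n=3$, one must add exactly the series $\sum_{i\ge1}\mathrm{bd}\,(X^i_\varphi)^\pm$.*

### Method

Alfes, Maglione and Voll [AMV], following Gunnells and Rodriguez Villegas [GRV], let Hecke operators act on valuations by summing over superlattices. They show that the Ehrhart coefficients form an eigenbasis in rank zero. We use this action, in type $\mathsf A$, to prove that certain valuations do not exist.

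We first find a Hecke eigenbasis in the plane. We then construct a "wedge" operator that lowers the dimension by one. On simple translation invariant valuations in dimension three, its image is Hecke stable and satisfies one linear equation. No eigenvector satisfies that equation, because a Bernoulli number or an $L$-value is nonzero. So the image is zero. This lets us turn the valuation into a modular symbol for $\mathrm{SL}_3(\mathbb Z)$, and those are known. Higher dimensions reduce to dimension three.

## 2. Quoted results

**(Q1)** A valuation is determined by its values on unimodular simplices ([BK]; see [LS, §2]). For $Z\in \mathrm{Val}_n^r$, the function $\partial Z:=Z^{r-1}$ is uniquely determined and lies in $\mathrm{Val}_n^{r-1}$. Moreover $Z^{r-j}=\partial^jZ$ and $\partial L^r_i=L^{r-1}_{i-1}$ [LS, §§2–3].

**(Q2)** For a unimodular simplex $T$ and $k\ge1$, Brion's formula [Br] reads
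$$\sum_{z\in kT\cap\mathbb Z^n}e^z=\sum_ve^{kv}\prod_{v'\ne v}(1-e^{v'-v})^{-1},$$
where $v,v'$ run over the vertices of $T$.

**(Q3)** There are $s_k$ eigenforms of weight $k$, and $s_k=0$ for $k<12$. Each is determined by its eigenvalues $a_p=O(p^{k/2})$. The Euler product gives $L(\varphi,s)\neq0$ for $s>k/2+1$ [Se, Ch. VII].

For $\varepsilon=\pm1$ and even $w\ge2$, let $\mathrm{Per}^\varepsilon_w$ be the space of homogeneous polynomials of degree $w$ with
$$F(y,x)=\varepsilon F(x,y),\quad F(-x,y)=-\varepsilon F(x,y),\quad F(x,y)=F(x,x+y)+F(x+y,y).\tag{1}$$
By the Eichler–Shimura theorem, $\dim \mathrm{Per}_w^+=s_{w+2}$ and $\dim \mathrm{Per}_w^-=s_{w+2}+1$ [KZ, §1].

**(Q4)** Call a map $\Phi$ from ordered bases of $\mathbb Z^3$ to a rational representation $M$ a *modular symbol* if it is $\mathrm{SL}_3(\mathbb Z)$ equivariant, alternating, unchanged by sign changes of its arguments, and satisfies
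$$\Phi(x,y,z)=\Phi(x,x+y,z)+\Phi(x+y,y,z).\tag{2}$$
By Bykovskii's presentation of the Steinberg module [CP, Theorem B] and Borel–Serre duality [BS], the space of modular symbols is dual to $H^3(\mathrm{SL}_3(\mathbb Z),M^*)$.

Let $M_{a,b}$ be the irreducible representation of highest weight $(a,b)$ in the basis of fundamental weights. For $a\ne b$ its cohomology is Eisenstein and is computed in [BHHM, §§4, 6]. We need only
$$\dim H^3(\mathrm{SL}_3(\mathbb Z),M_{a,b})\le s_{b+2}\qquad(a\in\{0,1\},\ b>a).$$
Since $\mathrm{Hom}(\mathbb C^3,S_r)^*=M_{0,r-1}\oplus M_{1,r}$, it follows that *for $r\ge2$ the modular symbols with values in $\mathrm{Hom}(\mathbb C^3,S_r)$ form a space of dimension at most $s_{r+1}+s_{r+2}$.*

## 3. Simplex polynomials and Hecke operators

We say *$\varepsilon$-symmetric* for symmetric if $\varepsilon=+$ and for alternating if $\varepsilon=-$.

**Lemma 3.** *For $Z\in \mathrm{Val}_n^{r,\varepsilon}$ there are unique $\varepsilon$-symmetric homogeneous polynomials $f_N(t_1,\dots,t_N)$ of degree $r$, for $1\le N\le n+1$, such that*
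$$Z(\mathrm{conv}(v_1,\dots,v_N))=f_N(v_1,\dots,v_N)$$
*for all unimodular simplices, positively oriented if $N=n+1$. They determine $Z$, and $Z$ is simple if and only if $f_1=\dots=f_n=0$. This always holds if $\varepsilon=-$. The polynomials of $\partial Z$ are $\partial f_N:=\sum_i\partial_if_N$.*

*For $N\ge3$ and $a+d=b+c$, with $w$ denoting the remaining variables,*
$$f_N(a,b,c,w)+f_N(b,d,c,w)-f_{N-1}(b,c,w)=f_N(a,b,d,w)+f_N(a,d,c,w)-f_{N-1}(a,d,w).\tag{F}$$

*Proof.* We use the following density principle. A polynomial in $N$ variables is zero if it vanishes on the ordered vertices of all translates by $\mathbb Ze_1$ of one unimodular simplex. Indeed, evaluating linear forms on these tuples gives a Zariski dense set.

Let $T=\mathrm{conv}(0,e_1,\dots,e_{N-1})$. For $l\ge N$ and $l'\ne l$, the transvection $e_l\mapsto e_l+e_{l'}$ fixes $T$. Hence $q_j=\partial^jZ(T)$ does not involve $e_l$. If $\varepsilon=-$ and $N\le n$, the reflection $e_n\mapsto-e_n$ then gives $q_j=0$. In all cases
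$$f_N=\sum_jq_j(t_2-t_1,\dots,t_N-t_1)\,t_1^j/j!$$
has the required values. Density gives uniqueness, symmetry and the formula for $\partial$. Determination and the criterion for simplicity follow from (Q1), applied also in a lattice hyperplane.

For (F), take the convex hull of a unimodular parallelogram $a,b,d,c$ and further vertices $w$. Cut it along either diagonal and apply density. ∎

Let $K_n^{r,\varepsilon}=\ker\partial\subset \mathrm{Val}_n^{r,\varepsilon}$ be the space of translation invariant valuations. Applying rank–nullity to $\partial$ on each $\partial^j\mathrm{Val}_n^{r,\varepsilon}$ gives
$$\dim \mathrm{Val}_n^{r,\varepsilon}\le\dim K_n^{r,\varepsilon}+\sum_{m<r}\dim\bigl(K_n^{m,\varepsilon}\cap\partial\,\mathrm{Val}_n^{m+1,\varepsilon}\bigr).\tag{3}$$
Lemma 3 shows that $\dim K_n^{0,+}\le n+1$ and $K_n^{0,-}=K_n^{1,\pm}=0$.

For $Z\in K_n^{r,+}$ with $r\ge2$, we have $f_1=0$, and $f_2$ is a multiple of $(t_1-t_2)^r$. The multiple is zero for odd $r$. Note that $L_1^r\in K_n^{r,+}$ for $r\geq 2$. For even $r$, (Q2) shows that its multiple is $B_r/r!\ne0$, where $B_r$ is the Bernoulli number.

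**Hecke operators.** For a lattice $\Lambda\supset\mathbb Z^n$, choose $g$ with $g\Lambda=\mathbb Z^n$ and $\det g>0$. Then $Z^\Lambda(P)=g^{-1}Z(gP)$ does not depend on $g$. For a prime $p$ put
$$T_pZ=\sum_{[\Lambda:\mathbb Z^n]=p}Z^\Lambda .$$
This operator preserves $\mathrm{Val}_n^{r,\pm}$, simplicity and translation invariance.

Each point of $p^{-1}\mathbb Z^n\setminus\mathbb Z^n$ lies in exactly one of these lattices. The double counting of [GRV, AMV] therefore gives $T_pL^r(P)=(p+\dots+p^{n-1})L^r(P)+p^{-r}L^r(pP)$. Hence
$$T_pL_i^r=(p+\dots+p^{n-1}+p^{i-r})L_i^r.\tag{4}$$

## 4. A Hecke eigenbasis in the plane

Let $\mathcal B_m^\varepsilon$ be the space of $\varepsilon$-symmetric homogeneous polynomials of degree $m$ in three variables with
$$h(a,b,c)+h(b,d,c)=h(a,b,d)+h(a,d,c)\qquad(a+d=b+c).\tag{5}$$
Let $\mathcal A_m^\varepsilon$ be its translation invariant subspace. The plus cases of the next two lemmas are essentially in [FLR].

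**Lemma 4.** *We have $\mathcal A^\varepsilon_m=0$ for $m=1$ and for even $m>0$. For odd $m\ge3$, $\dim\mathcal A_m^\varepsilon=1+s_{m+1}+s_{m+3}$.*

*Proof.* For translation invariant $h$, the substitution $t\mapsto a+d-t$ turns (5) into
$$(1+(-1)^m)\bigl(h(a,b,c)-h(a,b,d)\bigr)=0.$$
For even $m$, this makes $h$ periodic in its last variable. By symmetry $h$ is then constant.

For odd $m$ there is no condition. The translation invariant symmetric polynomials are freely generated in degrees 2 and 3. The alternating ones are their multiples by the Vandermonde cubic. For either sign and $m\ge3$, the dimension is $1+\lfloor(m-3)/6\rfloor=1+s_{m+1}+s_{m+3}$. ∎

**Lemma 5.** *Let $m\ge3$ be odd and $h\in\mathcal A_m^\varepsilon\cap\partial\mathcal B^\varepsilon_{m+1}$. Then*
$$h(0,x,x+y)=(x+y)F(x+y,y)-xF(x,y)$$
*for some $F$ satisfying (1) such that $xyF$ is a homogeneous polynomial of degree $m+1$. If $\varepsilon=-$, then $F$ is a polynomial. The space of such $h$ has dimension at most $1+s_{m+1}$.*

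*Proof.* Let $h=\partial f$ with $f\in\mathcal B^\varepsilon_{m+1}$, and put $\bar t=(t_1+t_2+t_3)/3$. Then $g=f-\bar th$ is translation invariant of even degree. Put $q(x,y)=f(0,x,y)+f(x,x+y,y)$. The two triangles are point reflections of each other. So their sum is unchanged by a common translation, and
$$q(t_2-t_1,t_3-t_1)=2g(t)+(t_1-\bar t)h(t).$$
We have $q(y,x)=\varepsilon q(x,y)$, and (5) says that $q(x,y)=q(y,-x)$. Thus $F=q/(xy)$ satisfies the first two relations in (1).

Apply the displayed identity to the three cyclic orderings of $(0,x,x+y)$ and subtract. This gives
$$y\,h(0,x,x+y)=q(x+y,y)-q(x,y),\qquad x\,h(0,x,x+y)=q(x,y)-q(x,x+y).$$
The first equation is the asserted formula. Comparing it with the second gives the last relation in (1).

If $\varepsilon=-$, then $q$ is odd in each variable, so $F\in \mathrm{Per}^-_{m-1}$. If $\varepsilon=+$, then $F\in \mathrm{Per}^+_{m-1}$ as soon as the coefficient of $x^{m+1}$ in $q$ vanishes. Now apply (Q3). ∎

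**The valuations $X$, $Y$, $E$.** Split each integral in §1 at a base point. Then each of $X^i_\varphi$, $Y_\varphi$, $E^{d,i}$ is a sum, over oriented edges, of a function that is additive under subdivision and odd under reversal. So each is a simple valuation.

The integrals telescope around the polygon. Hence $X^1_\varphi$, $Y_\varphi$, $E^{d,1}$ are translation invariant. For $i\ge2$, the binomial theorem gives translation covariance with $\partial X^i_\varphi=X^{i-1}_\varphi$ and $\partial E^{d,i}=E^{d,i-1}$.

For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $\det g>0$ we have $g\omega_\tau=(c\tau+d)\omega_{g\tau}$. So $g^{-1}X^i_\varphi(gP)$ is obtained from $X^i_\varphi(P)$ by replacing $\varphi(\tau)$ with $\det(g)(c\tau+d)^{-k}\varphi(g\tau)$. For $Y_\varphi$ there is one more factor $\det g$. This proves $\mathrm{SL}_2(\mathbb Z)$ equivariance and the first two formulas in
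$$T_pX^i_\varphi=p^{2-k}a_p(\varphi)X^i_\varphi,\qquad T_pY_\varphi=p^{3-k}a_p(\varphi)Y_\varphi,\qquad T_pE^{d,i}=(p+p^{-d})E^{d,i}.\tag{6}$$
The third holds because exactly one of the $p+1$ superlattices contains $u/p$. Reflections reverse the boundary orientation, so $E^{d,i}$ has sign minus.

Put $D=\partial_1^2-2\partial_1\partial_2$. For a planar valuation $Z$ of sign plus, define
$$\kappa(Z)=(Df_3)(1,1,0).$$

**Proposition 6.** *Let $m\ge3$ be odd. Let $\varphi$ and $\psi$ run over the eigenforms of weights $m+1$ and $m+3$. Then*
$$\{L_1^m,\ (X^1_\varphi)^+,\ Y_\psi^+\}\quad\text{and}\quad\{E^{m-1,1},\ (X^1_\varphi)^-,\ Y_\psi^-\}$$
*are bases of $K_2^{m,+}$ and $K_2^{m,-}$. Each consists of Hecke eigenvectors with pairwise distinct systems of eigenvalues. The functional $\kappa$ is nonzero on every member of the first basis.*

*Proof.* We evaluate on a triangle $(a,b,0)$ with $\det(a,b)=1$, and put $x=b-a$. The value of $E^{m-1,1}$ is $x^m-b^m+a^m\ne0$. Since $\det(a,x)=\det(b,x)=1$, the values of $X^1_\varphi$ and $Y_\psi$ are
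$$\int_0^{i\infty}\varphi(\tau)\bigl[b(\tau b+x)^{m-1}-a(\tau a+x)^{m-1}\bigr]d\tau,\qquad\int_0^{i\infty}\psi(\tau)\bigl[(\tau b+x)^m-(\tau a+x)^m\bigr]d\tau .$$
Both have the form
$$\sum_{j=-1}^{m-1}\alpha_j\,x^j(b^{m-j}-a^{m-j}).\tag{7}$$
In both cases, $\alpha_0$ and $\alpha_1$ are nonzero multiples of $L$-values at points of $\{k-1,k-2,k-3\}$, where $k\ge12$ is the weight. By (Q3), $\alpha_0\alpha_1\ne0$.

By (Q2), the value of $L_1^m$ also has the form (7), with
$$\alpha_j=\frac{B_{j+1}B_{m-j}}{(j+1)!\,(m-j)!}.$$
Here $\alpha_{-1}\alpha_1\ne0$.

The $j$-th polynomial in (7) vanishes to order exactly $j+1$ along $a=b$. It is symmetric in $a,b$ for odd $j$ and alternating for even $j$. So the minus part is nonzero if $\alpha_0\ne0$.

For the plus part, apply $D$ at $a=b=1$. The terms with $j\ge3$ give zero. So does the term $j=-1$: it is a multiple of $\int_0^1(sa+(1-s)b)^mds$, and $\int_0^1s^2ds=2\int_0^1s(1-s)ds$. Therefore $\kappa=6(m-1)\alpha_1\neq0$.

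By (4) and (6), the eigenvalues of $p^mT_p$ in either list are
$$p^{m+1}+p,\qquad p\,a_p(\varphi),\qquad a_p(\psi).$$
The first system differs from the others by its growth. If $a_p(\psi)=p\,a_p(\varphi)$ for all $p$, the Hecke recursions give $\psi=\varphi'/(2\pi i)$. This is impossible, because differentiating $\varphi(-1/\tau)=\tau^{m+1}\varphi(\tau)$ shows that $\varphi'$ is not modular of weight $m+3$.

So both lists are linearly independent. They span by Lemma 4, since the elements of $K_2^{m,\varepsilon}$ are simple and hence embed in $\mathcal A_m^\varepsilon$. ∎

A Hecke stable subspace is spanned by a subset of such a basis. This gives our main tool.

**Corollary 7.** *Let $m\geq 3$ be odd. A subspace of $K_2^{m,+}$ that is stable under all $T_p$ and annihilated by $\kappa$ is zero.*

We also see that $L_i^r\ne0$ for $1\le i\le n+r$. Indeed, a power of $\partial$ maps it to some $L^0_j$ or to some $L_1^m$ with $m\ge2$. These tensors have different degrees of homogeneity under dilation, so they are linearly independent.

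**Proof of Theorem 1(c).** The valuations $L_i^r$, $X^i_\varphi$, $E^{d,i}$ are homogeneous of degree $i$, and $Y_\varphi$ of degree one. If $r-i$ is even and positive, $\partial^{i-1}$ maps the listed valuations of degree $i$ to distinct members of the bases in Proposition 6. Otherwise only $L_i^r$ has degree $i$. So the list is independent.

For the minus sign, (3) and Lemmas 4 and 5 give the matching upper bound $\lfloor(r-1)/2\rfloor+c(r)$.

For the plus sign, Lemma 4 gives $K_2^{m,+}=\mathbb CL_1^m$ for even $m>0$. Let $m\geq3$ be odd and $\partial Z'\in K_2^{m,+}$, with $Z'$ of sign plus. Then the polynomials $f_1,f_2$ of $Z'$ are translation invariant. Subtracting a multiple of $L_1^{m+1}$ makes $Z'$ simple, so Lemma 5 applies. Now (3) gives the matching bound $r+2+c(r)$. ∎

## 5. The wedge operator

Let $Z\in K_{n+1}^{r,+}$, and let $P\subset\mathbb R^n$ be a lattice polytope. For an integral affine function $\lambda$ that is nonnegative on $P$, put
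$$W(P,\lambda)=\{(v,y):v\in P,\ 0\le y\le\lambda(v)\},\qquad\widehat Z(P,\lambda)=\pi\bigl(Z(W(P,\lambda))-Z(P)\bigr).$$
Here $\pi$ sets $e_{n+1}=0$.

The valuation $\pi Z$ is invariant under the shears $\sigma_\lambda(v,y)=(v,y+\lambda(v))$. The polytope $W(P,\lambda+\mu)$ is the union of $W(P,\lambda)$ and $\sigma_\lambda W(P,\mu)$, and these meet in $\sigma_\lambda P$. So $\widehat Z(P,\lambda)$ is additive in $\lambda$. We extend it linearly to all rational affine functions. It is a valuation in $P$. Define
$$RZ(P)=\frac1{r+1}\sum_{j=1}^ne_j\,\widehat Z(P,e_j^*).$$
Any pair of dual rational bases gives the same sum, so $RZ$ is $\mathrm{GL}_n(\mathbb Z)$ equivariant. Also
$$RZ(P+y)=RZ(P)+\frac{y}{r+1}\,\widehat Z(P,1).\tag{8}$$
Thus $RZ\in \mathrm{Val}_n^{r+1,+}$ and $\partial^2RZ=0$.

**Lemma 8.** *The simplex polynomials $g_N$ of $RZ$ satisfy*
$$\partial_ig_N(t)=f_{N+1}(t,t_i)-f_N(t),\tag{9}$$
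$$(Dg_N)(a,a,w)=(\partial_1f_N)(a,a,w)\qquad(N\ge2).\tag{10}$$

*Proof.* Let $G_i$ be the right side of (9). Let $T$ be a unimodular simplex with vertices $v_j$, and choose integral affine functions with $\lambda_i(v_j)=\delta_{ij}$. Then $W(T,\lambda_i)$ is the unimodular simplex $\mathrm{conv}(T,v_i+e_{n+1})$. Hence $\widehat Z(T,\lambda)=\sum_i\lambda(v_i)G_i(v)$, and so $(r+1)g_N=\sum_it_iG_i$.

In (F) for $f_{N+1}$, put $b=a+x$ and $d=c+x$, and differentiate at $x=0$. This gives $\partial_jG_i=\partial_iG_j$. Euler's identity now yields (9).

Finally, apply $\partial_a-2\partial_b$ to $\partial_1g_N(a,b,w)=f_{N+1}(a,a,b,w)-f_N(a,b,w)$ and set $b=a$. By symmetry the terms from $f_{N+1}$ cancel, and (10) remains. ∎

**Lemma 9.** *If $Z\in K_3^{r,+}$ is simple, then $R\,T_pZ=p(1+T_p)RZ$.*

*Proof.* We compute the contribution of each superlattice $\Lambda$ to $\widehat{T_pZ}(P,\lambda)$. By linearity we may assume that $\lambda\ge0$ on $P$ and that $\lambda$ is $p$ times an integral affine function.

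The lattice $\mathbb Z^2\oplus p^{-1}\mathbb Z$ contributes $\widehat Z(P,p\lambda)=p\widehat Z(P,\lambda)$.

Every other $\Lambda$ equals $\sigma_\mu(\Lambda'\oplus\mathbb Z)$, where $\mu$ is an integral linear form and $[\Lambda':\mathbb Z^2]=p$. Each $\Lambda'$ arises from exactly $p$ lattices $\Lambda$. Put $Z'=\pi Z^{\Lambda'\oplus\mathbb Z}$, and write $[\alpha,\beta]$ for the region over $P$ between the graphs of $\alpha$ and $\beta$. Then $\Lambda$ contributes $Z'[\alpha,\alpha+\lambda]$, where $\alpha=l-\mu$ for an integer $l$ large enough that $\alpha\geq0$ on $P$.

Cutting $[0,\alpha+\lambda]$ in two ways gives
$$Z'[0,\alpha]+Z'[\alpha,\alpha+\lambda]=Z'[0,\lambda]+Z'[\lambda,\lambda+\alpha].$$
Since $\lambda$ is integral on $\Lambda'$, the valuation $Z'$ is invariant under $\sigma_\lambda$. So the first and last terms agree, and the contribution is
$$Z'[0,\lambda]=g^{-1}\widehat Z(gP,\lambda\circ g^{-1}),\qquad\text{where }g\Lambda'=\mathbb Z^2.$$
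The bases $(ge_j)$ and $(e_j^*\circ g^{-1})$ are dual. Hence $\Lambda$ contributes $(RZ)^{\Lambda'}$ to $R\,T_pZ$. ∎

## 6. Simple valuations in dimension three

In this section $Z\in \mathrm{Val}_3^{r,\varepsilon}$ is simple, $f=f_4$, and $t=(t_1,t_2,t_3)$. Let $\Delta_i$ be the forward difference in $t_i$ with step $x$. A polynomial *vanishes on diagonals* if it is zero whenever two of its arguments agree.

**Lemma 10.** *There is a unique $U(t;x)\in x^{-1}\mathbb C[t,x]$ with $U(0;x)=0$ and*
$$\Delta_iU(t;x)=f(t,t_i+x)\qquad(i=1,2,3).\tag{11}$$
*The coefficient of $x^j$ in $U$ lies in $\mathcal B^\varepsilon_{r-j}$. If $f$ vanishes on diagonals, then $U$ is a polynomial.*

*Proof.* Put $u_i=f(t,t_i+x)$. Relation (F) at $(a,b,c,d,w)=(t_1,t_2,t_1+x,t_2+x,t_3)$ says that $\Delta_2u_1=\Delta_1u_2$. By symmetry, $\Delta_ju_i=\Delta_iu_j$ for all $i,j$.

Write $\Delta_i=x\partial_iJ_i$, where $J_i=1+x\partial_i/2!+\cdots$ is invertible on polynomials. Then the form $\sum_iJ_i^{-1}u_i\,dt_i$ is closed. Let $xU$ be its primitive vanishing at $t=0$. This solves (11), and $U$ is a polynomial if $x$ divides every $u_i$. Uniqueness is clear, and it implies that $U$ is homogeneous of degree $r$ and $\varepsilon$-symmetric in $t$.

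Let $T\subset\mathbb R^2$ be a positively oriented unimodular triangle with vertices $v=(v_1,v_2,v_3)$. Build $W(T,\lambda)$ by raising one vertex by one unit at a time. Each step adds a unimodular tetrahedron, so (11) gives
$$Z(W(T,\lambda))=U(v+\lambda(v)e_3;e_3)-U(v;e_3).\tag{12}$$
Now cut the wedge over a unimodular parallelogram along either diagonal. By (12) and density, the difference of the two sides of (5) for $U$ is unchanged under
$$(a,b,c)\mapsto(a,b,c)+(\lambda(a),\lambda(b),\lambda(c))\,x.$$
The admissible triples of values of $\lambda$ are Zariski dense. So this difference does not depend on $a,b,c$. It vanishes at $a=b=c$, and is therefore zero. ∎

**Lemma 11.** *Suppose also that $Z\neq0$ is translation invariant and $r\ge1$. Then:*

1. *$U$ is translation invariant and odd in $t$, and $\varepsilon=(-1)^r$.*
2. *$f$ vanishes on diagonals, and so does $U(\,\cdot\,;x)$.*

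*Proof.* (1) The expression $U(t_1+x,t_2+x,t_3+x;x)-U(t;x)$ is killed by every $\Delta_i$. So it equals $\beta x^r$ for a constant $\beta$. By (12), the unit cube has value $2\beta e_3^r$. This value is invariant under cyclic permutation of the coordinates, so $\beta=0$. Thus $U$ is translation invariant in $t$, and $Z$ vanishes on all prisms $P\times[0,1]$.

By Lemma 4 and $U(0;x)=0$, the function $U$ is odd in $t$. Hence $U(t;-x)=-(-1)^rU(t;x)$. The identity
$$f(a,b,c,d)=U(d,b,c;d-a)-U(a,b,c;d-a)$$
then shows that exchanging $a$ and $d$ multiplies $f$ by $(-1)^r$.

(2) The claim about $f$ is clear if $\varepsilon=-$. Let $\varepsilon=+$, so that $r$ is even. Consider the image under $R$ of the space of *all* simple elements of $K_3^{r,+}$.

* It lies in $K_2^{r+1,+}$, by (8) and the vanishing on prisms.
* It is Hecke stable, by Lemma 9.
* It is annihilated by $\kappa$, by (10) with $N=3$, since $f_3=0$.

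By Corollary 7 this image is zero. So (9) gives $f(t,t_i)=0$.

Finally, (11) now shows that $U(a,b,b;x)$ is periodic in $a$. It therefore equals $U(b,b,b;x)=0$. ∎

**Theorem 12.** *Let $r\ge1$. Every simple element of $K_3^{r,+}$ is zero. Moreover,*
$$\dim K_3^{r,-}\le s_{r+1}+s_{r+3},\qquad\dim\bigl(K_3^{r,-}\cap\partial\,\mathrm{Val}_3^{r+1,-}\bigr)\le s_{r+1}.$$

*Proof.* Let $Z\in K_3^{r,\varepsilon}$ be simple. We may assume that $r\ge2$ and $\varepsilon=(-1)^r$. Write $\nabla_y$ for the forward difference in $x$ with step $y$.

By Lemmas 10 and 11, $U(0,x,x+y;z)$ is a polynomial divisible by $y$. So there is a unique polynomial $A(x;y,z)$ with
$$\nabla_yA(x;y,z)=U(0,x,x+y;z),\qquad A(0;y,z)=0.\tag{13}$$
It is homogeneous of degree $r$ and linear in $Z$. It determines $U$, and hence $Z$.

We have $-U(0,-x-y,-x;z)=\varepsilon U(0,x,x+y;z)$ and $U(t;-z)=-\varepsilon U(t;z)$. Uniqueness and homogeneity therefore give
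$$A(-x;y,z)=\varepsilon A(x;y,z),\qquad A(x;-y,z)=A(x;y,-z)=-\varepsilon A(x;y,z).\tag{14}$$

*Step 1: exchanging $y$ and $z$.* By (11) and (13),
$$\nabla_y\nabla_zA(x;y,z)=U(-z,x,x+y;z)-U(0,x,x+y;z)=-f(-z,x,x+y,0).$$
The substitution $t\mapsto x-t$, followed by an even permutation, gives $f(-y,x,x+z,0)=\varepsilon f(-z,x,x+y,0)$. So $\nabla_y\nabla_z$ kills $A(x;y,z)-\varepsilon A(x;z,y)$. Therefore
$$A(x;y,z)-\varepsilon A(x;z,y)=x\,\gamma(y,z)\tag{15}$$
for a polynomial $\gamma$ of degree $r-1$. If $\varepsilon=+$, then $\gamma=0$ by (14). If $\varepsilon=-$, then $\gamma$ is symmetric and even in each variable.

*Step 2: a three-term relation.* Put $w=y+z$ and
$$C(x;y,z)=A(x;y,z)-A(x;y,w)-A(x;w,z).$$
Pass from $x$ to $x+y$ by way of $x-z$. Then (13) and (15) give
$$\nabla_yA(x;w,z)=U(0,x-z,x+y;z)-U(0,x,x-z;w)-z\gamma(w,z).$$
Consequently
$$\begin{aligned}\nabla_yC&=\bigl[U(0,x,x+y;z)-U(0,x-z,x+y;z)\bigr]\\&\qquad-\bigl[U(0,x,x+y;w)-U(0,x,x-z;w)\bigr]+z\gamma(w,z)\\&=f(0,x-z,x+y,x)-f(0,x,x-z,x+y)+z\gamma(w,z)\\&=z\gamma(w,z).\end{aligned}$$
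Thus
$$C(x;y,z)=xz\,\gamma(w,z)/y.\tag{16}$$
If $\varepsilon=-$, then (15) also gives
$$C(x;y,z)+C(x;z,y)=x\bigl(\gamma(y,z)-\gamma(y,w)-\gamma(w,z)\bigr).$$
Together with (16), this yields $yz\,\gamma(y,z)=yw\,\gamma(y,w)+wz\,\gamma(w,z)$. Hence $yz\,\gamma\in \mathrm{Per}^+_{r+1}$. So the condition $\gamma=0$ has codimension at most $s_{r+3}$ in $K_3^{r,-}$.

*Step 3: a modular symbol.* Assume $\gamma=0$. For a basis $x,y,z$ of $\mathbb Z^3$, define $\Phi_A(x,y,z)\in \mathrm{Hom}(\mathbb C^3,S_r)$ by
$$x\mapsto A(x;y,z),\qquad y\mapsto A(y;z,x),\qquad z\mapsto A(z;x,y).$$
By (14) and (15), a transposition of the arguments multiplies $\Phi_A$ by $\varepsilon$, and a sign change multiplies it by $-\varepsilon$.

We verify (2), now writing $w=x+y$. On the vector $z$, it is (16). On the vector $x=w-y$, the right side minus the left side is
$$A(x;w,z)-A(y;z,w)+A(w;y,z)-A(x;y,z).$$
Since $A(y;z,w)=A(-y;w,z)$, equation (13) turns this into $U(0,-y,x;z)+U(0,x,x+y;z)$. This is zero, by the substitution $t\mapsto x-t$ and the oddness of $U$. The case of the vector $y$ follows by symmetry.

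So $\Phi_A$ is a modular symbol if $\varepsilon=-$, and $\det\cdot\,\Phi_A$ is one if $\varepsilon=+$. In both cases the symbol determines $A$.

Let $\varepsilon=-$. Then $r$ is odd, so by (Q4) the valuations with $\gamma=0$ form a space of dimension at most $s_{r+1}$. With Step 2, this proves the bound for $K_3^{r,-}$.

Let $\varepsilon=+$. Then $r$ is even, so the space of modular symbols has dimension at most $s_{r+2}$. For $F\in \mathrm{Per}^+_r$, put $A_F(x;y,z)=F(y,z)$. By (1), $\det\cdot\,\Phi_{A_F}$ is also a modular symbol: on $z$, relation (2) is the three-term relation for $F$, and on $x$ and $y$ it is the symmetry of $F$. These symbols already form a space of dimension $s_{r+2}$. Hence $A=A_F$ for some $F$. Since $A(0;y,z)=0$, we get $A=0$ and $Z=0$.

*Step 4: valuations in the image of $\partial$.* Let $\varepsilon=-$ and $Z=\partial Z'$ with $Z'\in \mathrm{Val}_3^{r+1,-}$. It remains to show that $\gamma=0$.

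Let $U'$ be attached to $Z'$ by Lemma 10. The alternating polynomial $\sum_i\partial_iU'$ solves (11) for $f$, so it equals $U$. Apply Lemma 5 to each coefficient of $U$ and compare with (13). We obtain $A(x;y,z)=xF(x,y,z)$ for a polynomial $F$ that is alternating in its first two variables.

Thus $\gamma(y,z)=F(x,y,z)+F(x,z,y)$. Summing cyclically gives
$$\gamma(y,z)+\gamma(z,x)+\gamma(x,y)=0.$$
Setting $x=y=z$ gives $\gamma(y,y)=0$. Setting $x=y$ then gives $\gamma=0$. ∎

## 7. Completing the classification

**Pyramids.** Let $n\ge4$ and let $Z\in \mathrm{Val}_n^{r,\varepsilon}$ be simple. For $P\subset\mathbb R^{n-1}$ write
$$Z(\mathrm{conv}(P,e_n))=\sum_jZ_j(P)\,e_n^j,$$
where $Z_j(P)$ does not involve $e_n$. Each $Z_j$ is a simple equivariant valuation of sign $\varepsilon$. It is translation covariant, because $\mathrm{conv}(P+y,e_n)$ arises from $\mathrm{conv}(P,e_n)$ by the shear $e_n\mapsto e_n-y$ followed by translation by $y$.

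Thus *the coefficient of $w^j$ in $f_{n+1}(t,w)$ is the polynomial of a simple element of $\mathrm{Val}_{n-1}^{r-j,\varepsilon}$.*

**Proposition 13.** *For $n\ge3$, every simple element of $\mathrm{Val}_n^{r,+}$ is a multiple of the moment tensor $M^r(P)=\frac1{r!}\int_Pv^r\,dv=L^r_{n+r}(P)$.*

*Proof.* Let $n=3$. By Theorem 12, $\partial^r$ embeds the simple valuations of sign plus and rank $r$ in those of rank zero. The latter are the multiples of volume.

The polynomial of $M^r$ is $\eta_r/(n+r)!$, where $\eta_r$ is the sum of all monomials of degree $r$. For $n\ge4$, pyramids and induction give $f_{n+1}(t,w)=\sum_j\beta_j\,\eta_{r-j}(t)\,w^j$. By symmetry, $t_1^{r-j}w^j$ and $t_1^{r-j}t_2^j$ have the same coefficient. So $\beta_j=\beta_0$ for all $j$. ∎

A valuation of sign plus restricts to one on each coordinate subspace. Since $\partial M^r=M^{r-1}\ne0$, induction on the dimension gives:

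$(*)$ *If $r\ge1$ and $Z\in K_n^{r,+}$ vanishes on polytopes of dimension at most two, then $Z=0$.*

**Boundary sums.** Let $Z\in \mathrm{Val}_2^{r,\varepsilon}$ be simple, with polynomial $h=f_3$. For a primitive integral linear form $u$ on $\mathbb R^3$, choose $g\in \mathrm{SL}_3(\mathbb Z)$ with $u\circ g=e_3^*$. For $Q\subset\mathbb R^2$ and $y\in\mathbb Z^3$, put
$$Z_u(gQ+y)=\sum_jg\bigl(\partial^jZ(Q)\bigr)\,y^j/j!.$$
This is well defined by equivariance and covariance. Let $P^u$ be the face of $P$ on which $u$ is maximal, and define
$$\mathrm{bd}\,Z(P)=\sum_uZ_u(P^u).$$
The sum is finite because $Z$ is simple.

Each summand is a valuation. Indeed, let $P\cup Q$ be convex. If $u$ has the same maximum on $P$ and $Q$, then taking faces commutes with their union and intersection. If the maximum on $P$ is larger, then $(P\cup Q)^u=P^u$ and $(P\cap Q)^u=Q^u$.

So $\mathrm{bd}\,Z\in \mathrm{Val}_3^{r,\varepsilon}$, and $\mathrm{bd}$ commutes with $\partial$. If $\varepsilon=+$, then $\mathrm{bd}\,Z$ restricts to $2Z$ in the plane. If $\varepsilon=-$, its polynomial is $\delta h$, where
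$$\delta h(t_0,\dots,t_N)=\sum_i(-1)^ih(t_0,\dots,\widehat{t_i},\dots,t_N).$$

**Proof of Theorem 1(b).** By Proposition 13, the kernel of the restriction $\mathrm{Val}_3^{r,+}\to \mathrm{Val}_2^{r,+}$ is $\mathbb CL^r_{r+3}$. The other listed valuations of sign plus restrict to a basis, by part (c). This settles the plus part.

For the minus part, (3) and Theorem 12 give $\dim \mathrm{Val}_3^{r,-}\le c(r)$. It remains to prove independence.

If $\delta h=0$, then $h=\delta h_0$ with $h_0(a,b)=h(0,a,b)$. The alternating polynomial $h_0$ is a combination of the polynomials $(b-a)^d(b^{r-d}-a^{r-d})$ with $d$ even and $0\le d<r$. The term $d=0$ is killed by $\delta$, and the others give multiples of the polynomials of $E^{d,r-d}$. So the kernel of $\mathrm{bd}$ on $\mathrm{Val}_2^{r,-}$ lies in the span of the $E^{d,r-d}$. By part (c), the $c(r)$ valuations $\mathrm{bd}\,Z^-$ are independent. ∎

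**Proof of Theorem 1(a).** *The minus part.* By (b), every polynomial $f$ arising from $\mathrm{Val}_3^{r,-}$ has the form $\delta h$, so $\delta f=0$. For $Z\in \mathrm{Val}_4^{r,-}$, pyramids therefore give
$$\sum_{i=0}^4(-1)^if_5(t_0,\dots,\widehat{t_i},\dots,t_4,w)=0.$$
Put $t_0=w$. Since $f_5$ is alternating, only the term $i=0$ survives, so $f_5=0$. Pyramids and induction give $\mathrm{Val}_n^{r,-}=0$ for all $n\ge4$.

*The plus part.* We claim that $K_n^{r,+}=\mathbb CL_1^r$ for $n\ge4$ and $r\ge2$. By $(*)$ it suffices to treat $n=4$, and to show that $f_2=f_3=0$ after subtracting a multiple of $L_1^r$.

If $r$ is even, we can arrange $f_2=0$. Then $f_3=0$ by Lemma 4.

If $r$ is odd, then $f_2=0$ already. For $L_1^r$, the coefficient $\alpha_{-1}$ in (7) is nonzero. So we can arrange $f_3(a,a,b)=0$.

By $(*)$, the restriction of $Z$ to $\mathbb R^3$ is half the boundary sum of its restriction to $\mathbb R^2$. Thus $f_4$ is half the sum of $f_3$ over the four triples of its arguments. In particular,
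$$f_4(a,a,b,c)=f_3(a,b,c).\tag{17}$$
Now (9) gives $g_1=g_2=g_3=0$ for $RZ\in \mathrm{Val}_3^{r+1,+}$. So $RZ$ is simple, and by Proposition 13 it is a multiple of $M^{r+1}$. But $\partial^2RZ=0$, whereas $\partial^2M^{r+1}\ne0$. Hence $RZ=0$.

Equation (10) with $N=4$ now gives $(\partial_1f_4)(a,a,b,c)=0$. Differentiating (17) in $a$ yields $\partial_1f_3=0$, so $f_3=0$. This proves the claim.

Finally, (3) gives $\dim \mathrm{Val}_n^r\le(n+1)+(r-1)=n+r$. The $n+r$ Ehrhart tensors are independent, so they form a basis. ∎

**Proof of Corollary 2.** Such a valuation is the same as a sequence $Z^r\in \mathrm{Val}_n^r$ with $\partial Z^{r+1}=Z^r$. In the bases of Theorem 1, $\partial$ sends $L^r_i$ to $L^{r-1}_{i-1}$ and $\mathrm{bd}\,(X^i_\varphi)^\pm$ to $\mathrm{bd}\,(X^{i-1}_\varphi)^\pm$, where $X^0_\varphi=0$. It kills $\mathrm{bd}\,Y_\varphi^\pm$, and these never occur in its image. Comparing coefficients gives the result. ∎
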